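\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Strong shocks for soft potentials and gas mixtures]{Shock profiles of arbitrary strength for cutoff Boltzmann equations: soft potentials and gas mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Boltzmann equation with Grad's angular cutoff has a positive shock profile for every upstream Mach number greater than one. The kernel may have any homogeneity $-2<\gamma\le1$, so that hard, Maxwellian and moderately soft potentials are included. For $-1<\gamma\le 1$ the same holds for mixtures of any number of gases, with arbitrary masses and concentrations. The profiles are weak solutions, and solve the equation almost everywhere when $\gamma\geq0$. We regularize the problem in a slab, follow a global continuum of solutions issuing from the upstream state, and pass to the limit by means of {\it a priori} bounds. These bounds rest on the entropy dissipation and on a moment estimate adapted to the mean free path. No pointwise control of the density is needed.
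\end{abstract}

\maketitle

\section{Introduction and main results}

Consider $S\geq1$ monatomic gases with molecular masses $m_1,\dots,m_S>0$, and set $\V:=\{1,\dots,S\}\times\R^3$. A point of $\V$ is denoted by its velocity $v=(\xi,v_\perp)\in\R\times\R^2$, and $m$ is the mass of its species. Integrals over $\V$ include the sum over species. This paper deals with the shock structure problem
\[
\begin{cases}
\xi\,\partial_xf=Q(f) & \mbox{ in }\R\times\V,\\
f(x,\cdot)\to M_\pm & \mbox{ as }x\to\pm\infty,
\end{cases}
\leqno{(P)}
\]
where:
\begin{itemize}
\item $Q(f)=Q^+(f)-Q^-(f):=\int_\V\int_{\mathbb S^2}B\,(f'f'_*-ff_*)\,d\sigma\,dv_*$, and $d\sigma$ has total mass one;
\item with $w:=v-v_*$, $\beta:=m_*/(m+m_*)$ and $G:=(1-\beta)v+\beta v_*$, the velocities after a collision are $v'=G+\beta|w|\sigma$ and $v_*'=G-(1-\beta)|w|\sigma$, and species are unchanged;
\item $B=|w|^\gamma b_{ij}(\cos\vartheta)$, where $i,j$ are the species of $v,v_*$, $\cos\vartheta=\sigma\cdot w/|w|$, and
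\begin{equation}\label{grad}
b_{ij}=b_{ji}\in L^\infty(-1,1),\qquad b_{ij}\geq0,\qquad b_{ij}\not\equiv0;
\end{equation}
\item $M_\pm$ are Maxwellians, by which we mean functions with components
\[
n_i\Big(\frac{m_i}{2\pi T}\Big)^{3/2}e^{-m_i|v-ue_1|^2/2T},\qquad n_i>0,\ T>0,\ u\in\R .
\]
\end{itemize}
Condition \eqref{grad} is Grad's cutoff assumption. We write $\br v:=(1+m|v|^2)^{1/2}$, $L^1_k:=L^1(\V,\br v^kdv)$, and $[\phi]:=\phi'+\phi'_*-\phi-\phi_*$. The density, the fluxes and the entropy dissipation of $h\geq0$ are
\begin{gather*}
\rho:=\int mh,\qquad j_i:=\int\xi h_i,\qquad P:=\int m\xi^2h,\qquad E:=\int m\xi|v|^2h,\\
D(h):=\frac14\iiint B\,(h'h'_*-hh_*)\log\frac{h'h'_*}{hh_*}.
\end{gather*}
We put $J(h):=(j_1,\dots,j_S,P,E)$ and $q:=\sum m_ij_i$.

A Maxwellian has pressure $p=T\sum n_i$ and sound speed $c_s=\sqrt{5p/3\rho}$. It is determined by its fluxes through
\begin{equation}\label{RH}
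4qu^2-5Pu+E=0,\qquad n_i=j_i/u,\qquad p=P-qu .
\end{equation}
Suppose that $M_-$ has Mach number $\mathrm{Ma}:=u_-/c_s>1$. Then exactly one other Maxwellian $M_+$ has the same fluxes. It is the Rankine--Hugoniot state, with velocity $u_+=\frac14(1+3\,\mathrm{Ma}^{-2})u_-$.

Let $\mathcal T$ be the set of $\phi\in C^2_c(\V)$ which vanish near $v=0$. A measurable function $f\geq0$ is called a \textit{shock profile} if:
\begin{enumerate}
\item[(a)] for each $\phi\in\mathcal T$, we have $\iiint B\,|[\phi]|\,ff_*\in L^1_{\rm loc}(\R)$ and
\begin{equation}\label{weak}
\frac d{dx}\int\xi\phi f=\frac12\iiint B\,[\phi]\,ff_*\quad\mbox{ in }\mathcal D'(\R);
\end{equation}
\item[(b)] $J(f(x))=J(M_-)$ for a.e.\ $x$;
\item[(c)] $\displaystyle\lim_{X\to\pm\infty}\int_X^{X+1}\|f(x)-M_\pm\|_{L^1_k}\,dx=0$ for every $k\geq0$.
\end{enumerate}
Our aim is to construct such a profile without any restriction on $\mathrm{Ma}$.

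The existence of \textit{weak} shocks, with $\mathrm{Ma}$ close to $1$, is well understood. It was proved by Nicolaenko and Thurber \cite{NT} for hard spheres, and by Caflisch and Nicolaenko \cite{CN} for cutoff hard potentials. Liu and Yu \cite{LY} obtained positivity, and other constructions are due to M\'etivier and Zumbrun \cite{MZ} and to Pogan and Zumbrun \cite{PZ}. Albritton, Bedrossian and Novack \cite{ABN} treated the Landau equation, and Wynter \cite{Wy} treated long range potentials. Very recently, Duan, Li and Zhang \cite{DLZ} constructed weak shocks for binary mixtures with cutoff and $-3<\gamma\le1$. All these works are perturbative. Large amplitudes have been reached for model equations, see e.g.\ \cite{Go} and the discussion in \cite{ABN}. For the Boltzmann equation, the existence of large shocks is listed in \cite{PZ} among the fundamental open problems of the theory.

Regarding large stationary solutions, the closest results are those of Arkeryd and Nouri \cite{AN95,AN00}, who constructed $L^1$ solutions in a bounded slab. From them we take the use of mass as a space variable, test functions vanishing near the singular velocities, and the control of small velocities by the entropy dissipation.

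We are mainly interested in $\gamma<1$. In this range a molecule of speed $|v|\gg1$ has a mean free path of order $|v|^{1-\gamma}$. Fast molecules can therefore carry energy and entropy over arbitrarily long distances, while a cold and dense layer may be arbitrarily thin. Both effects have to be controlled in the limit of a long slab.

Our approach resembles the scheme that Kaufmann, Ramos Quoirin and Umezu \cite{KRU} used for indefinite concave-convex elliptic problems. They regularize a problem to which global bifurcation theory does not apply, obtain continua issuing from the trivial solutions, and bound them independently of the regularization. The limit does not collapse, because each continuum must cross a fixed hypersurface on which solutions stay away from the trivial one. Here the trivial solution is $M_-$, and the parameter measures the resistance offered by the downstream wall. The hypersurface prescribes, in effect, the fraction of the slab occupied by subsonic gas. Since only one point of each continuum is needed, a direct compactness argument takes the place of Whyburn's theorem. Normalizations in a slab are classical for travelling fronts \cite{BNS}, and entropy flux inequalities for boundary layers appear in \cite{BGH}.

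The first theorem concerns a single gas.

\begin{theorem}\label{thm1}
Let $S=1$ and $-2<\gamma\le1$, and assume \eqref{grad}. For every Maxwellian $M_-$ with $\mathrm{Ma}>1$, the following assertions hold:
\begin{enumerate}
\item[(i)] $(P)$ has a shock profile $f$. It is invariant under the orthogonal transformations of $v_\perp$, and $\int_\R D(f(x))\,dx<\infty$.
\item[(ii)] $f>0$ a.e. If $\gamma\geq0$, then $Q^\pm(f)\in L^1_{\rm loc}(\R\times\{v\neq0\})$, the function $f(\cdot,v)$ is locally absolutely continuous for a.e.\ $v$, and the equation in $(P)$ holds a.e. Moreover, in this case $f(x)\to M_\pm$ in $L^1_{\rm loc}(\{\xi\ne0\})$ as $x\to\pm\infty$.
\end{enumerate}
\end{theorem}

The second one concerns mixtures.

\begin{theorem}\label{thm2}
Let $S\geq2$ and $-1<\gamma\le1$, and assume \eqref{grad}. Then assertions (i) and (ii) of Theorem \ref{thm1} hold for all masses $m_1,\dots,m_S$ and every Maxwellian $M_-$ with $\mathrm{Ma}>1$.
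\end{theorem}

\begin{rem}
By Galilean invariance and reflection, every compressive planar shock of the Euler equations is covered. We do not prove boundedness, uniqueness or stability of the profiles, nor a rate in (c). The very soft potentials $\gamma\le-2$ ($\gamma\le-1$ for mixtures) remain open.
\end{rem}

\section{Preliminaries and examples}

From now on, all distribution functions are invariant under the orthogonal transformations of $v_\perp$. We write $M:=M_-$ and $b:=b_{ij}$, and set
\[
\alpha:=2\ \mbox{ if }S=1,\qquad\alpha:=1\ \mbox{ if }S\geq2 .
\]
Both theorems then assume $-\alpha<\gamma\le1$. The positive constants $c,C$ may depend on $M$, the masses and $B$, but not on $x$ or on the parameter $\e$ introduced below.

Collisions preserve $|w|$, $\br v^2+\br{v_*}^2$ and the measure $B\,dv\,dv_*d\sigma$, and they change each velocity by at most $2|w|$. By Taylor's formula, and conservation of momentum if $S=1$,
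\begin{equation}\label{taylor}
|[\phi]|\le C|w|^\alpha\sup_{|\tilde v-v|\le3|w|}|\nabla^\alpha\phi(\tilde v)|,
\end{equation}
where $\tilde v$ runs over all species.

For fixed $v,v_*$, the components $\xi'$ and $\xi'_*$ are uniformly distributed on intervals of length comparable to $|w|$. As $b$ is bounded, we can fix $\eta\in(0,1)$ such that
\begin{equation}\label{Sigma}
\Sigma=\Sigma(v,v_*):=\{\sigma:|\xi'|,|\xi_*'|\geq\eta|w|\}\quad\mbox{satisfies}\quad\int_\Sigma b\,d\sigma\geq\frac12\int b\,d\sigma .
\end{equation}
We shall also use the elementary inequality
\begin{equation}\label{elem}
s\le Ks'+\frac{(s-s')\log(s/s')}{\log K}\qquad(s,s'\geq0,\ K>1)
\end{equation}
and, with $h$ symmetric as above, the identities
\begin{align}
\iint mm_*\,\xi\,|w|^2hh_*&=\rho E+q\int m|v|^2h-2qP,\label{id1}\\
\iint mm_*\,\xi\xi_*|w|^2hh_*&=2(qE-P^2).\label{id2}
\end{align}

\begin{lem}\label{lem:eq}
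Let $0\le h\in L^1_2$ have no zero component. If $D(h)=0$, then $h$ is a Maxwellian.
\end{lem}

\noindent\textit{Proof.}
For a.e.\ $(G,|w|)$, the function $H(\sigma):=h'h'_*$ satisfies $H(\sigma)=H(\tilde\sigma)$ for a.e.\ pair with $b(\sigma\cdot\tilde\sigma)>0$. So $H$ is fixed by the averaging operator with kernel $b/\int b$. This operator has eigenvalues less than $1$ on nonconstant spherical harmonics, hence $H$ is constant. Thus $h'h'_*=hh_*$ a.e. It is classical \cite{CIP} that each component is then Gaussian. The relation for $i\neq j$ forces a common velocity and temperature. \qed\medskip

The relative entropy flux of $h$ is
\[
\Psi(h):=\int\xi\Big(h\log\frac hM-h+M\Big).
\]

\begin{lem}\label{lem:psi}
We have $\Psi(M_+)<0$. Moreover, $\Psi(N)>0$ for every Maxwellian $N\neq M$ close enough to $M$.
\end{lem}

\noindent\textit{Proof.}
Let $s:=u_+/u_-\in(\frac14,1)$. Then $p_+/p_-=(4-s)/(4s-1)$ and
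\[
\Psi(M_+)=-\frac12\Big(\sum j_i\Big)\Big(3\log\frac{4-s}{4s-1}+5\log s\Big).
\]
The last bracket vanishes at $s=1$ and has derivative $-20(1-s)^2/(s(4-s)(4s-1))$. So it is positive.

Next, let $n_i,u,T,\rho$ refer to $M$, and put $\bar n:=\sum n_i$. Write $N=Me^g$ with
\[
g=a_i+A\,\frac{m(\xi-u)}{\sqrt T}+\frac{A'}2\Big(\frac{m|v-ue_1|^2}T-3\Big).
\]
Gaussian integration gives
\[
\int Mg^2=\sum n_ia_i^2+\rho A^2+\tfrac32\bar nA'^2,\qquad\int(\xi-u)Mg^2=2A\sqrt T\Big(\sum n_ia_i+\bar nA'\Big).
\]
By the Cauchy--Schwarz inequality, the second integral is at most $c_s\int Mg^2$ in absolute value. Hence $\int\xi Mg^2\geq(u-c_s)\int Mg^2$. Since $\Psi(N)=\frac12\int\xi Mg^2$ up to terms cubic in $(a_i,A,A')$, the claim follows. \qed\medskip

Choose $\phi_\star\in C^2_c(\{\xi\neq0\})$ so that
\[
z(h):=\int\xi\phi_\star(h-M)\quad\mbox{satisfies}\quad z(M_+)=1 .
\]
For $M$, we have $qE-P^2=p(3\rho u^2-p)>0$, and the roots in \eqref{RH} are simple. We may thus fix $\delta\in(0,\frac14)$ such that every $J$ in the ball $\mathcal J:=\{|J-J(M)|\le2\delta\}$ has these properties:
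\begin{itemize}
\item $j_i$, $P$, $E$ and $qE-P^2$ are positive;
\item exactly two Maxwellians $N_\pm(J)$ have fluxes $J$, and $|z(N_-)|\le\frac14$, $|z(N_+)-1|\le\frac14$;
\item $\Psi(N_-)>0$, unless $N_-=M$.
\end{itemize}
Note that $J(h)\in\mathcal J$ implies $\rho\geq q^2/P\geq c$, $\int\xi^2h\le C$ and $|z(h)|\le C$.

For a kernel $\tilde B(v,v_*,\sigma)$, define $\tilde Q^+(h)$ by $\int\tilde Q^+(h)\phi=\iiint\tilde Bhh_*\phi'$, and set
\[
U(h):=\sup_{v_0\in\R^3}\int\frac{h(v)}{|v-v_0|}\,dv .
\]
Estimates like (i) below go back to Carleman \cite{Ca}. Assertion (ii) is a version of the theorem of Lions \cite{Li}, proved here as in \cite{BD}.

\begin{lem}\label{lem:gain}
\strut
\begin{enumerate}
\item[(i)] If $0\le\tilde B\le A|w|$ and $h\geq0$, then
\[
U(\tilde Q^+(h))\le CA\|h\|_1^2,\qquad\|\tilde Q^+(h)\|_2^2\le CA^2\|h\|_1^3\,U(h).
\]
\item[(ii)] If $\tilde B$ is bounded, then $\tilde Q^+$ maps weakly compact subsets of $L^1$ to relatively compact subsets of $L^1$.
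\end{enumerate}
\end{lem}

\noindent\textit{Proof.}
(i) Let $\mathsf s_{G,r}$ be the uniform probability on the sphere of center $G$ and radius $r$. We have $\tilde Q^+(h)\le A\iint|w|hh_*\,\mathsf s_{G,\beta|w|}$. Since $U(\mathsf s_{G,r})=1/r$, the first bound follows. The measure $\mathsf s_{0,r}*\mathsf s_{0,\tilde r}$ has density at most $(8\pi r\tilde r|\cdot|)^{-1}$, and radial mollification preserves this bound. Therefore
\[
\|\tilde Q^+(h)\|_2^2\le CA^2\iiiint\frac{h(v)h(v_*)h(\tilde v)h(\tilde v_*)}{|G-\tilde G|},
\]
and we integrate in $v$ first.

(ii) The map $\tilde Q^+$ is Lipschitz on bounded subsets of $L^1$. So we may assume that the functions $h$ are uniformly bounded and supported in a fixed ball. By the Stone--Weierstrass theorem, $\tilde B$ can be approximated in $L^1_{\rm loc}$ by finite sums of continuous kernels $k_1(v,v_*)k_0(v')$. It is thus enough to take $\tilde B=k_1(v,v_*)$ and one pair of species. Put $F(G,w):=k_1hh_*$, and let $\hat F$ be its Fourier transform in $G$. The Fourier transform of $\tilde Q^+(h)$ at $\zeta$ is
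\[
\int\hat F(\zeta,w)\,\frac{\sin(\beta|w||\zeta|)}{\beta|w||\zeta|}\,dw .
\]
As $|w|^{-2}$ is locally integrable, $\|\nabla\tilde Q^+(h)\|_2\le C\|F\|_2$. Rellich's theorem concludes the proof. \qed\medskip

Let us give some examples. An intermolecular force proportional to $(\text{distance})^{-s}$, with grazing collisions cut off, leads to $\gamma=(s-5)/(s-1)$. Theorem \ref{thm1} covers all $s>7/3$, and Theorem \ref{thm2} covers all $s>3$. Both include Maxwell molecules ($s=5$), as well as the variable hard sphere kernels, for which $b$ is constant and $0\le\gamma\le1$.

\section{Regularization scheme and global continuation}

For $0\le\e\le1$, let $\V_\e:=\{|\xi|\geq\e\}$ and
\[
B_\e:=\frac{B}{1+\e\br v^2+\e\br{v_*}^2}\;\mathbf 1_{\{|w|\geq\e/\eta\}}\,\mathbf 1_{\{v,v_*,v',v'_*\in\V_\e\}} .
\]
This kernel has the symmetries of $B$, and increases to $B_0=B$ as $\e\downarrow0$. If $v,v_*\in\V_\e$ and $|w|\geq\e/\eta$, then the indicators equal $1$ for all $\sigma\in\Sigma$. We denote by $Q_\e$, $Q_\e^+$ and $D_\e$ the corresponding operators, and write $Q^-_\e(h)=\nu_\e(h)h$. For $\e>0$,
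\begin{equation}\label{Be}
B_\e\le C\e^{-3}|w|,\qquad B_\e\le C(\e)\,(\br v+\br{v_*})^{-1}.
\end{equation}

Put $L:=1/\e$, $I:=[-L,L]$ and $M^\lambda:=e^{-\lambda m\xi}M$. The regularized problem is
\[
\begin{cases}
\xi\,\partial_xf=Q_\e(f) & \mbox{ in }I\times\V_\e,\\
f(-L,v)=M(v) & \mbox{ for }\xi\geq\e,\\
f(L,v)=M^\lambda(v) & \mbox{ for }\xi\le-\e,
\end{cases}
\leqno{(P_{\e,\lambda})}
\]
with $f:=0$ outside $\V_\e$. For $\lambda=0$, it has the trivial solution $M\mathbf 1_{\V_\e}$. Let $\Psi_\e$ be defined like $\Psi$, with integration over $\V_\e$ only. We measure the distance from the trivial solution by
\[
\Phi(f):=\big|J(f(0))-J(M\mathbf 1_{\V_\e})\big|+\Big|\frac1{2L}\int_Iz(f(x))\,dx\Big| .
\]
The integral $\int\xi M^\lambda$ tends to $-\infty$ superlinearly as $\lambda\to\infty$. Hence we can fix $\Lambda>0$ such that, for all small $\e$,
\begin{equation}\label{Lam}
\Lambda\,(P(M)+2)+\int_{\V_\e}\xi\,(M^\Lambda-M)<0 .
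\end{equation}

The following continuation principle is due to Leray, Schauder and Browder \cite{Br}.

\begin{theorem}\label{thm:B}
Let $\mathcal K$ be a nonempty closed convex subset of a Banach space, and let $\mathcal F:[0,\Lambda]\times\mathcal K\to\mathcal K$ be continuous with relatively compact range. Then $\{(\lambda,f):\mathcal F(\lambda,f)=f\}$ contains a connected set which meets both $\{\lambda=0\}$ and $\{\lambda=\Lambda\}$.
\end{theorem}

\begin{prop}\label{prop:slab}
For every small $\e>0$, there exist $\lambda\in[0,\Lambda]$ and a nonnegative solution $f_\e\in C^1(I;L^1)$ of $(P_{\e,\lambda})$ such that:
\begin{enumerate}
\item[(i)] $f_\e\in C(I;L^1_k)$ for all $k$, and $\|f_\e(x)\|_2\le\e^{-16}$;
\item[(ii)] $\Phi(f_\e)=\delta$, and $J(f_\e(x))$ is a constant belonging to $\mathcal J$;
\item[(iii)] $\Psi_\e(f_\e(x))$ is nonpositive and nonincreasing, and $\int_ID_\e(f_\e)\,dx\le C$.
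\end{enumerate}
\end{prop}

\noindent\textit{Proof.}
\underline{Step 1: a compact map}.
Given $0\le f\in C(I;L^1)$, set $g(x):=\min(1,\e^{-6}\|f(x)\|_1^{-2})$. Let $F=\mathcal F(\lambda,f)$ solve
\[
\xi\,\partial_xF+g\,\nu_\e(f)F=g\,Q^+_\e(f)
\]
with the boundary data of $(P_{\e,\lambda})$. Then
\[
0\le F\le M+M^\lambda+\e^{-1}\int_IQ^+_\e(\sqrt g\,f)\,dx,\qquad\|\sqrt g\,f\|_1\le\e^{-3}.
\]
By \eqref{Be} and Lemma \ref{lem:gain}(i), for small $\e$ we have $U(F)\le\e^{-12}$. If $U(f)\le\e^{-12}$, we also get $\|F\|_2\le\e^{-16}$. The second bound in \eqref{Be} shows that $\|F\|_{L^1_1}\le C(\e)$, and that $\|F\|_{L^1_{k+1}}$ is bounded in terms of $\e$, $k$ and $\sup_x\|f\|_{L^1_k}$. So, for suitable constants $R_k$ depending on $\e$, the map $\mathcal F(\lambda,\cdot)$ sends $\mathcal K:=C(I;\mathcal B)$ into itself, where
\[
\mathcal B:=\{h\geq0:\ h=0\mbox{ off }\V_\e,\ U(h)\le\e^{-12},\ \|h\|_2\le\e^{-16},\ \|h\|_{L^1_k}\le R_k\ \forall k\geq1\}.
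\]
The set $\mathcal B$ is convex and weakly compact in $L^1$. On it, all the $L^1_k$ topologies agree.

Since $B_\e$ is bounded, $\mathcal F$ is continuous and $\|\partial_xF\|_1\le C(\e)$. The set $Q_\e^+(\mathcal B)$ is relatively compact in $L^1$ by Lemma \ref{lem:gain}(ii). The set $\nu_\e(\mathcal B)$ is bounded in $L^\infty$ and relatively compact in $L^1_{\rm loc}$, and so is its convex hull. By Duhamel's formula, $F(x)$ stays in a fixed compact subset of $L^1$. The Arzel\`a--Ascoli theorem shows that $\mathcal F$ has relatively compact range. Let $\mathcal C_\e$ be the connected set of fixed points given by Theorem \ref{thm:B}.

\underline{Step 2: the entropy balance}.
A fixed point solves $\xi\partial_xf=gQ_\e(f)$, so its fluxes are constant. It is bounded below on $\V_\e$ by a Gaussian, and $f$, $Q_\e^\pm(f)$ are bounded in $L^2\cap L^1_k$ for all $k$. We may therefore multiply by $\log(f/M)$ and obtain
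\[
\frac d{dx}\Psi_\e(f)=-gD_\e(f).
\]
The bracket in the definition of $\Psi_\e$ is nonnegative, and at $x=-L$ it vanishes for $\xi>0$. Hence $\Psi_\e(f(-L))\le0$. For the same reason, the entropy flux relative to $M^\lambda$ is nonnegative at $x=L$. This flux exceeds $\Psi_\e$ by $\lambda P+\int_{\V_\e}\xi(M^\lambda-M)$. Consequently,
\begin{equation}\label{balance}
0\le\int_IgD_\e(f)\,dx\le\lambda P+\int_{\V_\e}\xi\,(M^\lambda-M).
\end{equation}

\underline{Step 3: crossing}.
If $\lambda=0$, then \eqref{balance} gives $Q_\e(f)=0$. Thus $f$ is the trivial solution, and $\Phi(f)=0$. If $\lambda=\Lambda$, then \eqref{Lam} and \eqref{balance} give $P>P(M)+2$, and so $\Phi(f)>1$. By connectedness, $\mathcal C_\e$ contains a point $(\lambda,f_\e)$ with $\Phi(f_\e)=\delta$. For small $\e$, its fluxes lie in $\mathcal J$. Then $\|f_\e(x)\|_1\le\e^{-2}\int\xi^2f_\e\le C\e^{-2}$, so that $g\equiv1$. The bound in (iii) is \eqref{balance}. \qed

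\section{A priori bounds}

Let us call $h\in L^1_4$ \textit{$\e$-admissible} if $h\geq0$, $h=0$ off $\V_\e$ and $J(h)\in\mathcal J$. The first estimate develops the idea of Arkeryd and Nouri \cite{AN95,AN00}.

\begin{lem}\label{lem:pairs}
Let $0<a\le1\le R$, $K\geq2$ and $\e\le\eta a/2$. Let $h$ be $\e$-admissible, and let $\iint_R$ denote integration over $|v|,|v_*|\le R$. Then
\begin{align}
\iint_R\mathbf 1_{\{|w|\geq a/2\}}\,hh_*&\le C(a,R)\Big(K+\frac{D_\e(h)}{\log K}\Big),\label{p1}\\
\iint_R\mathbf 1_{\{|v|\geq a\}}\,hh_*&\le C(a,R)\Big(\rho+K+\frac{D_\e(h)}{\log K}\Big),\label{p2}\\
\iint_R\mathbf 1_{\{|w|\le a\}}\,|\xi||w|^2hh_*&\le C(R)\,a\,\big(\rho+D_\e(h)\big).\label{p3}
\end{align}
\end{lem}

\noindent\textit{Proof.}
Let $\chi=\chi(|w|)\in[0,1]$ vanish for $|w|<\e/\eta$. Apply \eqref{elem} with $s=hh_*$ and $s'=h'h'_*$, and integrate against $\chi B_\e$ over $\sigma\in\Sigma$. Using \eqref{Sigma}, and exchanging primed and unprimed variables in the term with $s'$, we get
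\begin{equation}\label{AN}
\iint_R\chi|w|^\gamma hh_*\le C(R)\Big(\frac{D_\e(h)}{\log K}+K\iint_{|\xi|,|\xi_*|\geq\eta|w|}\chi|w|^\gamma hh_*\Big).
\end{equation}
For $\chi=\mathbf 1_{\{|w|\geq a/2\}}$, the last integrand is at most $C(a)\xi^2\xi_*^2hh_*$. This proves \eqref{p1}.

In \eqref{p2}, the part $|\xi|\geq a/2$ is at most $C(a)\rho$. On the remaining part, $|v_\perp|\geq a/2$. Hence $|w|\geq a/2$ for at least half of the rotations of $v_*$ about the $\xi$-axis, and \eqref{p1} applies.

Finally, take $K=2$ and $\chi=(|w|/a)^{4-\gamma}\mathbf 1_{\{\e/\eta\le|w|\le a\}}$ in \eqref{AN}. Note that $|w|<\e/\eta$ implies $|\xi|\geq\eta|w|$ on $\V_\e$, and that $|w|^4\le Ca^2\xi^2$ when $|\xi|\geq\eta|w|$ and $|w|\le a$. Thus
\[
\iint_R\mathbf 1_{\{|w|\le a\}}|w|^4hh_*\le C(R)\big(a^3D_\e(h)+a^2\rho\big).
\]
Since $|\xi||w|^2\le a\xi^2+|w|^4/a$, we obtain \eqref{p3}. \qed\medskip

In the next two statements, $f=f_\e$, $D=D_\e(f_\e)$ and $\mu_k(x):=\int_{|v|\geq1}|v|^kf$.

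The main step is a local moment bound. We use an inequality of Povzner--Elmroth type \cite{El} with two modifications. The weight decays in space on the scale of the mean free path. It is also larger near the plane $\xi=0$, where the fluxes give no information.

\begin{prop}\label{prop:mom}
For every $k$ there exists $C_k$ such that, for small $\e$,
\[
\int_{I'}\rho\,\mu_k\,dx\le C_k\quad\mbox{ on every interval }I'\subset I\mbox{ with }\int_{I'}\rho\,dx\le1 .
\]
\end{prop}

\noindent\textit{Proof.}
We fix $k\geq8$ and prove the bound for $\mu_{k-4}$. Constants may depend on $k$. The parameters $\tau_0,A,\tau_1,R,\tau_2$ will be chosen in this order, with $\tau_l\in(0,1)$.

Let $y(x):=\int_{-L}^x\rho$ and $y_0\in y(I)$. For $r\geq1$, set
\[
\kappa(r):=\frac{r^\gamma}{1+\e r^2},\qquad\psi(r):=r^k\Big(1+\tau_2|y-y_0|\frac{\kappa(r)}r\Big)^{-2},\qquad\Gamma:=\kappa\psi .
\]
Uniformly in $\e$, $\tau_2$ and $y$, we have
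\begin{equation}\label{psi}
k\psi\le r\psi_r\le(k+10)\psi,\qquad r^2|\psi_{rr}|\le C\psi,\qquad r|\psi_y|\le2\tau_2\Gamma ,
\end{equation}
and $0\le r\Gamma_r\le(k+11)\Gamma$. Take smooth functions with $\mathbf 1_{[2,\infty)}\le\chi_0\le\mathbf 1_{[1,\infty)}$ and $\mathbf 1_{[-1,1]}\le\chi_1\le\mathbf 1_{[-2,2]}$, and define
\[
\phi_0:=\chi_0(|v|)\,\psi(\br v),\qquad\phi_1:=\chi_1\Big(\frac\xi{\tau_1\br v}\Big)\phi_0,\qquad\phi:=\phi_0+A\phi_1 .
\]
For $v,v_*\in\V_\e$, put $W_l:=\int B_\e[\phi_l]\,d\sigma$. Let $\overline W$ be the average of $W_0+AW_1$ over the rotations of $v_*$ about the $\xi$-axis. Then $\int Q_\e(f)\phi=\frac12\iint\overline Wff_*$.

By symmetry, assume that $r:=\br v\geq r_*:=\br{v_*}$. Then $|w|\le Cr$, and $\br{v'},\br{v'_*}\le\sqrt2\,r$. We use \eqref{taylor} and \eqref{psi} when $|w|/r$ is small, and the bound $\phi_l\le\psi$ otherwise. Since $\alpha+\gamma>0$, this gives
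\begin{equation}\label{m1}
B_\e|[\phi_0]|\le C\Big(\frac{|w|}r\Big)^{\alpha+\gamma}\Gamma(r),\qquad|W_0|\le C_0\Gamma(r),\qquad|W_1|\le C(\tau_1)\Gamma(r).
\end{equation}
The uniform distribution of $\xi'$ and $\xi'_*$ gives
\begin{equation}\label{m2}
\int b\,(\phi_1'+\phi'_{1*})\,d\sigma\le C\tau_1\frac r{|w|}\,\psi(r).
\end{equation}
We take $R$ so large that $\br v\geq\tau_0R$ implies $|v|\geq2$, and we distinguish four cases.

\underline{Case 1: $r\geq R$ and $r_*\le\tau_0r$}.
For small $\tau_0$, $|w|$ is comparable to $r$. With $t:=2\beta(1-\beta)(1-\cos\vartheta)\in[0,1]$, we have
\[
\br{v'}^2=(1-t+O(\tau_0))\,r^2,\qquad\br{v'_*}^2=(t+O(\tau_0))\,r^2 .
\]
By \eqref{psi}, $\psi(sr)\le\max(s^4,s^{k+10})\psi(r)$. Hence $[\phi_0]\le(-2t(1-t)+C\tau_0)\psi(r)$. As $b$ is bounded and $0<t<1$ for a.e.\ $\sigma$, \eqref{Sigma} yields $\int_\Sigma b\,t(1-t)\,d\sigma\geq c$. We fix $\tau_0$ so that $W_0\le-2c_0\Gamma(r)$ with $c_0>0$. By \eqref{m2}, $W_1\le C\tau_1\Gamma(r)$. Thus $\overline W\le-c_0\Gamma(r)$ provided $A\tau_1$ is small.

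\underline{Case 2: $r\geq R$, $r_*>\tau_0r$, $|\xi|\le\tau_1r$ and $|\xi_*|\le\tau_1r_*$}.
Here $\phi_1=\phi_0=\psi$ at $v$ and $v_*$, so that $[\phi_1]\le[\phi_0]$. If $|w|\le\sqrt{\tau_1}\,r$, then \eqref{m1} gives $W_1\le C\tau_1^{(\alpha+\gamma)/2}\Gamma(r)$. If $|w|>\sqrt{\tau_1}\,r$ and $\tau_1$ is small, then \eqref{Sigma} and \eqref{m2} give $W_1\le0$.

For half of the rotations, $v_\perp\cdot v_{*\perp}\le0$, and so $|w|\geq|v_\perp|\geq cr$. For these, \eqref{Sigma} and \eqref{m2} give $W_1\le-c_1\Gamma(r)$, with $c_1>0$ independent of small $\tau_1$. Altogether,
\[
\overline W\le\Big(C_0-\tfrac12Ac_1+CA\tau_1^{(\alpha+\gamma)/2}\Big)\Gamma(r).
\]
We fix $A$, and then $\tau_1$, so that $\overline W\le-c_0\Gamma(r)$ in Cases 1 and 2.

\underline{Case 3: the other pairs with $r\geq R$}.
Now $\Gamma(r)\le C\Gamma(r_*)$, both speeds are at least $2$, and $\max(|\xi|,|\xi_*|)\geq\tau_0\tau_1R$. By \eqref{m1}, with $C$ independent of $R$,
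\[
\overline W\le-c_0\Gamma(r)+CR^{-2}\big(\xi^2\,\Gamma(r_*)+\xi_*^2\,\Gamma(r)\big).
\]

\underline{Case 4: $r<R$}.
Here $\overline W=0$ if $|v|,|v_*|<\frac15$. Otherwise, $|\overline W|+\Gamma(r)\le C(R)\psi(1)$.

To sum up these cases, let
\[
\mathcal I:=\iint_{\max(|v|,|v_*|)\geq1/5}\Gamma\big(\max(\br v,\br{v_*})\big)ff_*\ \geq\ c\rho\int_{|v|\geq1}\Gamma(\br v)f .
\]
Since $\int\xi^2f\le C$ and $\rho\geq c$, the positive term in Case 3 contributes at most $CR^{-2}\mathcal I$. We fix $R$ large, and estimate Case 4 by \eqref{p2}. The result is
\[
\int Q_\e(f)\phi\le-c\,\mathcal I+C\psi(1)(\rho+D).
\]
By \eqref{psi}, $\rho\int|\xi\phi_y|f\le C\tau_2\mathcal I$. We fix $\tau_2$ small, and arrive at
\[
\frac d{dx}\int\xi\phi f\le-c\,\mathcal I+\frac{C(\rho+D)}{(1+|y-y_0|)^2}.
\]
The boundary conditions give $\int\xi\phi f\le C$ at $x=-L$, and $\int\xi\phi f\geq-C$ at $x=L$. As $\rho\,dx=dy$ and $\int_ID\le C$, it follows that $\int_I\mathcal I\,dx\le C$. Finally, $\Gamma(r)\geq r^{k-4}/8$ where $|y-y_0|\le1$. \qed\medskip

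We can now exclude the concentration of mass in thin layers. For $0<a\le1$, set
\[
Y_a(h):=\iint_{\max(|v|,|v_*|)\geq a}(1+|w|)\,hh_* .
\]
By \eqref{taylor}, for each $\phi\in\mathcal T$ there exists $a$ such that
\begin{equation}\label{Ya}
\iiint B\,|[\phi]|\,hh_*\le C(\phi)\,Y_a(h).
\end{equation}

\begin{cor}\label{cor:ui}
Let $I'\subset I$ be an interval of length one. For small $\e$, we have $\int_{I'}\|f\|_{L^1_k}\,dx\le C_k$ for every $k$. Moreover, given $a,\theta\in(0,1]$, there exist $C(a,\theta)$ and $\e(a,\theta)>0$, independent of $I'$, such that
\begin{equation}\label{ui}
\int_\Omega\big(\|f\|_1+Y_a(f)\big)\,dx\le C(a,\theta)|\Omega|+\theta
\end{equation}
for all measurable $\Omega\subset I'$ and $\e\le\e(a,\theta)$.
\end{cor}

\noindent\textit{Proof.}
By \eqref{id1}, $\rho\le C+C\iint|\xi||w|^2ff_*$. We split the integral according to whether $\max(|v|,|v_*|)>R$ and whether $|w|\le a'$. From \eqref{p1} and \eqref{p3},
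\[
\rho\le C+\frac CR\,\rho\mu_4+C(R)\,a'(\rho+D)+C(a',R)\Big(K+\frac D{\log K}\Big).
\]
Choosing successively $R$ large, $a'$ small and $K$ large, we obtain, for small $\e$,
\begin{equation}\label{rho}
\rho\le C(\theta)+\theta\,(D+\rho\mu_4).
\end{equation}
Integrate this over an interval with $\int\rho\,dx=1$, and use Proposition \ref{prop:mom} with one fixed small $\theta$. We find that such an interval has length at least $c$. Hence $I'$ is covered by a bounded number of intervals of mass at most one. It follows that $\int_{I'}\rho\,(1+\mu_k)\,dx\le C_k$, which gives the first assertion.

Now \eqref{rho} yields \eqref{ui} for $\|f\|_1$. By \eqref{p2},
\[
Y_a(f)\le\frac CR\,\rho\mu_2+C(a,R)\Big(\rho+K+\frac D{\log K}\Big),
\]
and this yields \eqref{ui} for $Y_a(f)$. \qed\medskip

The last result of this section provides compactness in the velocity variable.

\begin{prop}\label{prop:comp}
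Let $0\le\e_n\to0$, and let $h_n$ be $\e_n$-admissible. Assume that $\|h_n\|_{L^1_4}$ and $D_{\e_n}(h_n)$ are bounded. Then, along a subsequence:
\begin{enumerate}
\item[(i)] $h_n\rightharpoonup h$ weakly in $L^1_3$, and $D(h)\le\liminf D_{\e_n}(h_n)$.
\item[(ii)] If $D_{\e_n}(h_n)\to0$, then $h$ is one of the Maxwellians $N_\pm(\lim J(h_n))$, and $h_n\to h$ strongly in $L^1_3$.
\item[(iii)] If $\e_n>0$, $D_{\e_n}(h_n)\le\e_n^{1/2}$ and $\|h_n\|_2\le\e_n^{-16}$, then also $\Psi_{\e_n}(h_n)\to\Psi(h)$.
\end{enumerate}
\end{prop}

\noindent\textit{Proof.}
(i) By \eqref{id2} and the moment bound, there exist $a,R_0>0$ such that the pairs with $|w|\geq2a$ and $|v|,|v_*|\le R_0$ have $h_n\otimes h_n$-measure at least $c$. Any given velocity is at distance at least $a$ from one member of such a pair. Hence
\[
\int_{|v_*|\le R_0,\ |v-v_*|\geq a}h_n(v_*)\,dv_*\geq c\quad\mbox{ for all }v .
\]
Let $\tilde B$ be the restriction of $B_{\e_n}$ to $\{|w|\geq a,\ \br v^2+\br{v_*}^2\le R^2\}$, with $R$ large. It is bounded by $C(R)$ and by $C|w|$. For large $n$, its collision frequency is at least $c(R)$ at the points of $\V_{\e_n}$ with $\br v\le R/2$. Integrating \eqref{elem} against $\tilde B$ in $(v_*,\sigma)$, we find
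\[
h_n\le C(R)K\,\tilde Q^+(h_n)+d_n,\qquad\|d_n\|_1\le\frac{C(R)}{\log K}+\frac C{R^4}.
\]
Thus, for every $\theta>0$, there is a kernel of this kind, with gain term $Q^+_{(\theta)}$, such that
\begin{equation}\label{dom}
h_n\le C(\theta)\,Q^+_{(\theta)}(h_n)+d_n,\qquad d_n\geq0,\quad\|d_n\|_1\le\theta .
\end{equation}
Apply \eqref{dom} first with some $\theta'>0$. By Lemma \ref{lem:gain}(i), there exist $0\le\tilde h_n\le h_n$ with $U(\tilde h_n)\le C(\theta')$ and $\|h_n-\tilde h_n\|_1\le\theta'$. By the same lemma, $Q^+_{(\theta)}(\tilde h_n)$ is bounded in $L^2$. It differs from $Q^+_{(\theta)}(h_n)$ by at most $C(\theta)\theta'$ in $L^1$. Taking $\theta'$ small in terms of $\theta$, we see from \eqref{dom} that $h_n$ lies within distance $2\theta$ in $L^1$ of a bounded subset of $L^2$. Weak compactness follows from the Dunford--Pettis theorem.

We then have $h_n\otimes h_n\rightharpoonup h\otimes h$. By convexity and monotonicity of the kernels, $D_\e(h)\le\liminf D_{\e_n}(h_n)$ for each $\e>0$. It remains to let $\e\downarrow0$.

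(ii) By (i) and Lemma \ref{lem:eq}, $h$ is a Maxwellian with the limiting fluxes. Fix $\e>0$. By the Cauchy--Schwarz inequality,
\[
\|\nu_\e(h_n)h_n-Q_\e^+(h_n)\|_1\le C(\e)\,D_\e(h_n)^{1/2}\to0 .
\]
A subsequence of $Q_\e^+(h_n)$ converges strongly by Lemma \ref{lem:gain}(ii). Also, $\nu_\e(h_n)\to\nu_\e(h)>0$ pointwise on $\V_\e$. So a subsequence of $h_n$ converges a.e.\ on $\V_\e$. As $\e$ is arbitrary, the weak convergence is strong.

(iii) It suffices to show that $\int\xi h_n\log h_n$ converges to $\int\xi h\log h$. Put $K_0:=1+\sup h$ and $k_0:=\frac12\min_{|v|\le1}h$. By (ii), the sets $\{h_n>K_0\}$ and $\{|v|\le1,\ h_n<k_0\}$ have measure tending to $0$.

Given $v$, consider the pairs $(v_*,\sigma)$, with $v_*$ of the same species as $v$, such that
\begin{equation}\label{good}
|v_*|\le1,\quad|w|\geq\tfrac12,\quad\sigma\in\Sigma,\quad h_n(v_*)\geq k_0,\quad h_n(v')\le K_0,\quad h_n(v'_*)\le K_0 .
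\end{equation}
The first three conditions define a set of $b\,dv_*d\sigma$-measure at least $c$. For fixed $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are injective where $|\cos\vartheta|<1$, with Jacobians $(1\mp\cos\vartheta)/8$. Treating separately the directions with $|\cos\vartheta|$ close to $1$, we see that the last three conditions remove a set of measure $o(1)$, uniformly in $v$.

Let $K:=\max(K_0,2K_0^2/k_0)$. If $h_n(v)>K$ and \eqref{good} holds, then $h_nh_{n*}\geq2h_n'h'_{n*}$ and $B_{\e_n}\geq c\br v^{-4}b$. Consequently,
\[
\int_{h_n>K}\br v^{-4}h_n\le CD_{\e_n}(h_n)\le C\e_n^{1/2},\qquad\mbox{whence}\qquad\int_{h_n>K}\br v^2h_n\le C\e_n^{1/8}
\]
by interpolation with the bound in $L^1_4$. Splitting at the level $\e_n^{-64}$ and using the $L^2$ bound, we get $\int_{h_n>K}h_n\log^2h_n\le C\log^2\e_n$. By the Cauchy--Schwarz inequality, $\int_{h_n>K}|\xi|h_n\log h_n\to0$.

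On $\{h_n\le K\}$, we have $|h_n\log h_n|\le C\br v^2h_n+Ce^{-\br v^2/2}$. The contribution of this set converges to $\int\xi h\log h$, by (ii) and Vitali's theorem. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Proof of assertion (i) in Theorems \ref{thm1} and \ref{thm2}}

Take $\e_n\downarrow0$, and let $f_n:=f_{\e_n}$ be defined on $I_n=[-L_n,L_n]$. We pass to subsequences without relabelling. Write
\[
D_n(x):=D_{\e_n}(f_n(x)),\qquad\Psi_n(x):=\Psi_{\e_n}(f_n(x)),\qquad z_n(x):=z(f_n(x)),
\]
and let $\bar z_n$ be the mean of $z_n$ over $I_n$. We may assume that $J(f_n)\to J\in\mathcal J$, and we write $N_\pm:=N_\pm(J)$. By Proposition \ref{prop:slab}(ii),
\begin{equation}\label{phase}
|J-J(M)|+\lim|\bar z_n|=\delta .
\end{equation}
By \eqref{Ya} and Corollary \ref{cor:ui}, for each $\phi\in C_c^2(\{\xi\ne0\})$ the functions $\int\xi\phi f_n$ are uniformly bounded and uniformly equicontinuous. In particular, this holds for $z_n$.

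\underline{Step 1: the transition set is small}.
Let
\[
Z_n:=\{x:\ |x|\le L_n-1,\ \tfrac13\le z_n(x)\le\tfrac23\}.
\]
We claim that there is $d>0$ such that $\int_x^{x+1}D_n\geq d$ for all $x\in Z_n$ and all large $n$. Otherwise, this integral tends to $0$ for some $x_n\in Z_n$. Fix $s\in(0,1)$. By Corollary \ref{cor:ui} and Chebyshev's inequality, there exist $x'_n\in[x_n,x_n+s]$ with $D_n(x_n')\to0$ and $\|f_n(x_n')\|_{L^1_4}\le C/s$. By Proposition \ref{prop:comp}(ii), $z_n(x'_n)$ tends to $z(N_-)\le\frac14$ or to $z(N_+)\geq\frac34$. For small $s$, this contradicts equicontinuity.

Since $\int_{I_n}D_n\le C$, it follows that $Z_n$ is covered by a bounded number of intervals of length $2$.

\underline{Step 2: both end states occur}.
For a large constant $K$, let $\mathcal G_n$ be the set of $x\in I_n$ such that
\[
D_n(x)\le\e_n^{1/2},\qquad\|f_n(x)\|_{L^1_4}\le K,\qquad\operatorname{dist}(x,Z_n\cup\partial I_n)\geq\e_n^{-1/2}.
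\]
By Step 1 and Corollary \ref{cor:ui}, $|I_n\setminus\mathcal G_n|\le(C/K+o(1))|I_n|$. Proposition \ref{prop:comp}(iii) applies to any sequence of points of $\mathcal G_n$. So we can write $\mathcal G_n=\mathcal G_n^-\cup\mathcal G_n^+$, with
\[
z_n\to z(N_\pm)\quad\mbox{and}\quad\Psi_n\to\Psi(N_\pm)\quad\mbox{ uniformly on }\mathcal G_n^\pm .
\]
Recall that $|z_n|\le C$. If $\mathcal G_n^-$ were empty along a subsequence, then $\lim|\bar z_n|\geq\frac34-C/K$. For large $K$, this contradicts \eqref{phase}. Hence $\mathcal G_n^-\neq\emptyset$ for large $n$.

Since $\Psi_n\le0$, we deduce that $\Psi(N_-)\le0$. By the choice of $\delta$, this means that $N_-=M$. Therefore $J=J(M)$, $N_+=M_+$, and $|\bar z_n|\to\delta$ by \eqref{phase}. If $\mathcal G_n^+$ were empty along a subsequence, then $\delta\le C/K$, which is false for large $K$.

We may thus pick $x_n^\pm\in\mathcal G_n^\pm$. As $\Psi_n$ is nonincreasing and $\Psi(M_+)<0=\Psi(M)$, we have $x_n^-<x_n^+$ for large $n$.

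\underline{Step 3: locating the shock}.
By Step 1, we can cover $Z_n\cap[x_n^-,x_n^+]$ by a fixed number of intervals of bounded length, whose distances from each other and from $x_n^\pm$ tend to infinity. On each complementary interval in $[x_n^-,x_n^+]$, either $z_n<\frac13$ throughout or $z_n>\frac23$ throughout. The first of these intervals is of the former kind, and the last one is of the latter kind. Hence, after translating each $f_n$, there exist $X_0>0$ and $l_n\to\infty$ such that $f_n$ is defined on $[-l_n,l_n]$ and
\begin{equation}\label{sides}
z_n<\tfrac13\ \mbox{ on }[-l_n,-X_0],\qquad z_n>\tfrac23\ \mbox{ on }[X_0,l_n].
\end{equation}

\underline{Step 4: passage to the limit}.
Take a countable dense subset of $C^2_c(\{\xi\ne0\})$ containing $\phi_\star$. We may assume that $\int\xi\phi f_n$ converges locally uniformly for each $\phi$ in this set. Put $H_n:=\|f_n\|_{L^1_4}+D_n$, which is bounded in $L^1_{\rm loc}(\R)$. By Fatou's lemma, $\liminf H_n(x)<\infty$ for a.e.\ $x$.

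For such $x$, Proposition \ref{prop:comp}(i) applies to every subsequence along which $H_n(x)$ is bounded. All the resulting weak limits coincide, because their integrals against $\xi\phi$ are prescribed. We call the limit $f(x)$. It is measurable in $x$ by Pettis' theorem, and $J(f(x))=J(M)$, which is (b). For each $\theta>0$,
\[
D(f(x))\le\liminf\big(D_n(x)+\theta\|f_n(x)\|_{L^1_4}\big).
\]
Integrating over bounded intervals and letting $\theta\to0$, we get $\int_\R D(f)\,dx\le C$.

Let $\phi\in\mathcal T$. The kernels $\int B_{\e_n}[\phi]\,d\sigma$ converge a.e., and are bounded by $C(1+|w|)$. Hence, along every subsequence with $H_n(x)$ bounded,
\[
\iiint B_{\e_n}[\phi]f_nf_{n*}\to\iiint B\,[\phi]ff_* .
\]
On a bounded interval, the set $\{H_n>K\}$ has measure at most $C/K$. So this convergence holds locally in measure in $x$. The same is true of $Y_a(f_n)$, and of $\int\varphi f_n$ for bounded $\varphi$. By \eqref{Ya}, \eqref{ui} and Vitali's theorem, all these convergences hold in $L^1_{\rm loc}(\R)$. This proves (a). It also shows that $f$ satisfies the bounds of Corollary \ref{cor:ui} on every unit interval.

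\underline{Step 5: the limits at infinity}.
Let $X_n\to+\infty$, and put $d_n:=\int_{X_n}^{X_n+1}D(f)\,dx\to0$. For a fixed $K$, let $\Omega_n$ be the set of $x\in[X_n,X_n+1]$ with $D(f(x))\le\sqrt{d_n}$ and $\|f(x)\|_{L^1_4}\le K$. Its complement in this interval has measure at most $C/K+o(1)$.

By Proposition \ref{prop:comp}(ii) with $\e_n=0$, the $L^1$ distance from $f(x)$ to $\{M_-,M_+\}$ tends to $0$ uniformly on $\Omega_n$. By \eqref{sides}, $z(f(x))\geq\frac23$ for $x\geq X_0$, so $M_-$ is excluded. We estimate the complement of $\Omega_n$ by \eqref{ui} and let $K\to\infty$, to obtain
\[
\int_{X_n}^{X_n+1}\|f(x)-M_+\|_1\,dx\to0 .
\]
Interpolation with the moment bounds gives the same in every $L^1_k$. The argument at $-\infty$ is identical, with $z\le\frac13$. This proves (c). \qed

\subsection{Proof of assertion (ii) in Theorems \ref{thm1} and \ref{thm2}}

For a.e.\ $x$, we have $D(f(x))<\infty$. Hence $ff_*$ and $f'f'_*$ vanish together, for a.e.\ collision with $b>0$. It follows that $h:=M\mathbf 1_{\{f(x)>0\}}$ satisfies $D(h)=0$. No component of $h$ is zero, since $j_i>0$. By Lemma \ref{lem:eq}, $h$ is a Maxwellian, and so $f(x)>0$ a.e.

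Now let $\gamma\geq0$, so that $B\le C(1+|w|)$. Two molecules with speeds below $a$ have speeds below $5a$ after colliding. Therefore
\[
\int_{|v|\geq5a}\big(Q^+(f)+Q^-(f)\big)\,dv\le C\,Y_a(f).
\]
By \eqref{ui}, $Q^\pm(f)$ are locally integrable in $\R\times\{v\neq0\}$, and \eqref{weak} says that $\xi\partial_xf=Q^+(f)-Q^-(f)$ there. This gives the absolute continuity of $f(\cdot,v)$, and the equation a.e. Finally, \eqref{ui} shows that $x\mapsto f(x)$ is uniformly continuous on $\R$ with values in $L^1$ of any compact subset of $\{\xi\neq0\}$. Together with (c), this yields the convergence to $M_\pm$. \qed

\end{document}
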